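\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}
\usepackage[boxruled,vlined,linesnumbered]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\TL}{\tilde{O}}
\newcommand{\DIA}{\diamond}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QU}{\textnormal{\textsc{Query}}}
\newcommand{\DO}{\textnormal{\textsc{Do}}}

\title{A Simple Fault Tolerant Distance Oracle\\ with Constant Query Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dey and Gupta [ESA 2024] showed that an undirected and unweighted graph can be stored in $\TL(n^2)$ space so that, with high probability, the distance between two vertices after the failure of two edges is reported in $O(1)$ time. We give a short proof of this theorem. Our oracle is deterministic, uses one kind of table, and needs no case analysis on the positions of the faults. The same proof handles any fixed number $f$ of edge faults, with $O(n^2\log^{2f} n)$ space and $O(1)$ worst-case query time.
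\end{abstract}

\section{Introduction}

When a few links of a network fail, a precomputed distance table becomes unreliable, and searching the damaged network for every request is slow. A \emph{fault-tolerant distance oracle} prepares for the failures in advance. It preprocesses a graph $G$ with $n$ vertices and then answers the following query:
\begin{center}
Given vertices $s,t$ and a set $F$ of faulty edges, what is the distance from $s$ to $t$ in $G\setminus F$?
\end{center}
Its two main costs are space and query time. Following \cite{DG24b}, we write $\DO(f)$ for an oracle that allows $|F|\le f$. Table~\ref{table} lists the exact oracles closest to our work.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|l|c|}
\hline
Oracle & Space & Query time & Remarks & Ref\\
\hline
$\DO(1)$ & $O(n^2\log n)$ & $O(1)$ & directed, weighted & \cite{DTCR08}\\
$\DO(2)$ & $O(n^2\log^3 n)$ & $O(\log n)$ & directed, weighted & \cite{DP09}\\
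$\DO(f)$ & $O(n^4)$ & $O(1)$ & weighted & \cite{DR22}\\
$\DO(f)$ & $O(n^2\log^2(nW))$ & $\log^{O(f^2)}(nW)$ & weights in $\{1,\dots,W\}$ & \cite{DG24a}\\
$\DO(2)$ & $\TL(n^2)$ & $O(1)$ & unweighted, randomised & \cite{DG24b}\\
\hline
$\DO(f)$ & $O(n^2\log^{2f} n)$ & $O(1)$ & unweighted, deterministic & here\\
\hline
\end{tabular}
\caption{Exact oracles for fixed $f$. Graphs are undirected unless noted, and $\TL$ hides factors polylogarithmic in $n$.}
\label{table}
\end{table}

Duan and Pettie \cite{DP09} obtained near-quadratic space for two faults through a long case analysis. Duan and Ren \cite{DR22} introduced \emph{maximisers}, which give constant query time for every fixed $f$ at the price of $O(n^4)$ space. Dey and Gupta reduced the space to near-quadratic, first with polylogarithmic query time \cite{DG24a} and then, for two faults in unweighted graphs, with constant query time \cite{DG24b}. We give a simpler proof of this last result, in the following stronger form.

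\begin{theorem}\label{thm:main}
Fix $f\ge1$. Every undirected and unweighted graph has a deterministic $\DO(f)$ that takes $O(n^2\log^{2f}n)$ space and answers each query exactly in $O(1)$ worst-case time.
\end{theorem}

The case $f=2$ gives the main theorem of \cite{DG24b}. We treat general $f$ because the proof is no longer; for $f\ge3$ we know of no earlier oracle with $\TL(n^2)$ space and constant query time. The only result used without proof is a standard data structure for finding ancestors in a tree. The constants that depend on $f$ are large, even for $f=2$, and we have not tried to reduce them.

\section{Overview}

Fix a shortest path between every two vertices of $G$, and call these paths \emph{segments}. With suitable tie-breaking, the shortest path $P$ from $s$ to $t$ in $G\setminus F$ is a concatenation of $O(f)$ segments \cite{ABKCM02}. So it is enough to find $O(1)$ candidates for an \emph{intermediate vertex}, by which we mean a vertex that cuts $P$ into two parts with fewer segments each, and to recurse.

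\subsection{Overview of the approach in \texorpdfstring{\cite{DR22,DG24b}}{earlier work}}

A maximiser is a set $F^*$ of at most $f$ edges whose removal makes the distance from $s$ to $t$ as large as possible, subject to some condition. Duan and Ren observed that if $F$ also satisfies the condition, then either $F^*$ contains an edge of $P$, or $P$ is also the shortest path avoiding $F^*$. The difficulty is to find a condition that $F$ satisfies and that keeps $F^*$ off the first and last segments of $P$. Their conditions name two more vertices, which is why they need $O(n^4)$ space.

Dey and Gupta \cite{DG24b} save space by first moving $s$ and $t$ along $P$ to random landmarks close to the faults. They distinguish cases by whether the faults lie on the original shortest path or on a one-fault replacement path, and by where $P$ leaves and rejoins these paths. Each case has its own sequence of maximisers. The argument also uses the one-fault oracle of \cite{DTCR08} and the trapezoids of \cite{CCFK17}.

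\subsection{Overview of our approach}

We cut each shortest path tree into \emph{blocks}, at the depths that are powers of two. A path from the root is \emph{clear} if no block that it meets contains a fault. The proof then has two independent steps.

\begin{enumerate}
\item \emph{Every segment from $s$ becomes clear when its start is moved forward to one of $O(1)$ candidates} (Section~\ref{sec:clear}). Moving the start changes the tree, so a harmless fault may become an obstruction. However, by the triangle inequality, a fault cannot obstruct once we are farther from $s$ than it is, and two jumps take us past the next fault. This step involves neither maximisers nor paths in $G\setminus F$.

\item \emph{If the first and last segments are clear, a stored list of $O(1)$ vertices contains an intermediate vertex} (Section~\ref{sec:inter}). We forbid the maximiser to use the depth ranges that contain no fault. What remains of the two segments lies in at most $2f$ blocks, which a search tree of constant size can guess.
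\end{enumerate}

The recursion, the maximisers, and the use of one maximiser's output to constrain the next are due to Duan and Ren \cite{DR22}. From Dey and Gupta \cite{DG24a,DG24b} we take the ideas of moving the endpoints along $P$ and of indexing maximisers by rounded distances, and the observation that branching on a maximiser's output costs only a constant factor in space. Our jumps adapt the way Demetrescu et al.\ \cite{DTCR08} cover an interval by two intervals whose length is a power of two. The search tree is the usual bounded search tree of parameterised algorithms. Our contribution is the notion of a clear segment and the two lemmas about it.

\section{Preliminaries}\label{sec:prelim}

We work in the word RAM model with $\Theta(\log n)$-bit words and measure space in words. Logarithms are to base two. The graph $G$ is simple. We assume that it is connected, since components can be treated separately. Throughout, $F$ is a set of at most $f$ edges, given by their endpoints. For a path $P$, let $|P|$ be its number of edges and $P[x,y]$ its subpath from $x$ to $y$. Two paths or edge sets \emph{meet} if they share an edge.

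To break ties, number the edges $1,2,\dots$ and give the $i$-th edge the weight $1+2^{-i}$. Write $w(\cdot)$ for total weight. Distinct edge sets have distinct weights, and a set with fewer edges is lighter. The weights are used only in the preprocessing and the analysis.

Let $st\DIA F$ be the unique lightest path from $s$ to $t$ in $G\setminus F$. If there is no such path, its length and weight are $\infty$. Thus a query asks for $|st\DIA F|$. By uniqueness, the subpath of $st\DIA F$ from $x$ to $y$ is $xy\DIA F$.

We write $st$ for $st\DIA\emptyset$ and call these paths \emph{segments}. Single vertices and single edges are segments, and so are subpaths and reversals of segments. The segments starting at $s$ form a shortest path tree $T_s$ rooted at $s$. A path is \emph{$k$-decomposable} if it is a concatenation of $k+1$ segments, some of which may be single vertices. The next lemma is due to Afek et al.; we include a proof for completeness.

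\begin{lemma}[\cite{ABKCM02}]\label{lem:decomp}
If the path $P=st\DIA F$ exists, then it is $2f$-decomposable.
\end{lemma}

\begin{proof}
While the remainder of $P$ is not a segment, cut off its shortest prefix that is not a segment. Each such prefix is a segment followed by an edge, so it suffices to show that there are at most $f$ of them.

Suppose that we cut off $P_0,\dots,P_f$. Let $Q_i$ be the segment with the same ends as $P_i$, so that $w(Q_i)<w(P_i)$. The $f+1$ sets $Q_i\cap F$ are linearly dependent as vectors in $\mathbb{F}_2^{F}$. Hence there is a nonempty index set $K$ such that each fault lies on an even number of the $Q_i$ with $i\in K$. Take the sum modulo two of $P\setminus\bigcup_{i\in K}P_i$ and all these $Q_i$. This edge set avoids $F$ and is lighter than $P$. Its vertices of odd degree are exactly $s$ and $t$, so it contains a path from $s$ to $t$. This contradicts the choice of $P$.
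\end{proof}

\begin{lemma}[Level ancestors \cite{BF04}]\label{lem:la}
A rooted tree on $n$ vertices can be stored in $O(n)$ space so that the ancestor of a given vertex at a given depth is found in $O(1)$ time.
\end{lemma}

\section{The oracle}\label{sec:oracle}

For a vertex $x$ and any edge $e=\{a,b\}$ of $G$, put
\[
d_x(e)=1+\min\{|xa|,|xb|\}.
\]
Both endpoints of $e$ are within distance $d_x(e)$ of $x$. If $e\in T_x$, then $d_x(e)$ is the depth of its \emph{lower} endpoint, the one farther from $x$.

\begin{definition}[Levels, anchors and blocks]
The \emph{level} of an edge $e$ of $T_x$ is $\ell=\lfloor\log d_x(e)\rfloor$. Its \emph{anchor} is the vertex at depth $2^\ell$ on the segment from $x$ to the lower endpoint of $e$. The edges of $T_x$ with a given anchor form a \emph{block} of $T_x$. We write $L_x(F)$ for the set of levels of the edges of $F\cap T_x$.
\end{definition}

If a segment $xp$ meets a block of $T_x$, then it passes through the anchor of that block. In particular, \emph{$xp$ meets at most one block of $T_x$ of each level.}

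\begin{definition}[Clear segment]
A segment $xp$ is \emph{clear from $x$} if no block of $T_x$ meets both $xp$ and $F$.
\end{definition}

\begin{definition}[Maximiser]
For vertices $x,y$ and an edge set $A$, let $\DD(x,y,A)$ be a set $F^*$ of at most $f$ edges, disjoint from $A$, that maximises $w(xy\DIA F^*)$. Ties are broken arbitrarily.
\end{definition}

We now describe the table. For all vertices $x,y$ and all sets $I,J\subseteq\{0,\dots,\lfloor\log n\rfloor\}$ of size at most $f$, build a \emph{search tree} whose nodes are labelled by edge sets. The root has the label
\[
A_0=\{e\in T_x:\lfloor\log d_x(e)\rfloor\notin I\}\ \cup\ \{e\in T_y:\lfloor\log d_y(e)\rfloor\notin J\}.
\]
A node with label $A$ and depth less than $2f$ has a child with label $A\cup B$ for each block $B$ of $T_x$ or $T_y$ that meets $\DD(x,y,A)$. Thus it has at most $2f$ children. For the label $A$ of every node, with $F^*=\DD(x,y,A)$, we put the following vertices in a list $H(x,y,I,J)$:
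\begin{itemize}
\item the endpoints of the edges of $F^*$;
\item if $xy\DIA F^*$ exists, the last vertex of its longest prefix that is a segment.
\end{itemize}

The search trees are then discarded. The oracle keeps the lists $H(x,y,I,J)$, a table of $\lfloor\log i\rfloor$ for $1\le i\le n$, and every tree $T_x$ with its parents, depths and level ancestor structure.

\section{Finding a clear segment}\label{sec:clear}

Fix $s$ and $F$. We define a small set of candidates that works for all segments from $s$ at once.

\begin{definition}[Jumps and candidates]
A fault $e\in F$ is \emph{ahead} of a vertex $x$ if $d_s(e)>|sx|$. If no fault is ahead of $x$, there are no jumps from $x$. Otherwise, the \emph{gap} $g$ at $x$ is the minimum of $d_s(e)-|sx|$ over the faults $e$ ahead of $x$, and we set
\[
\lambda=\begin{cases}
g & \text{if $g$ is a power of two (including $g=1$),}\\
g-2^{\lfloor\log g\rfloor} & \text{otherwise.}
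\end{cases}
\]
A \emph{jump} from $x$ picks any $e\in F\cap T_x$ with $d_x(e)\ge\lambda$, and moves $\lambda$ edges down $T_x$ towards the lower endpoint of $e$. Let $C(s,F)$ be the set of vertices reachable from $s$ by at most $2f$ jumps, including $s$ itself.
\end{definition}

Note that gaps are always measured from the original source $s$, while the direction of a jump is read from the current tree $T_x$.

\begin{lemma}\label{lem:clear}
Every segment $sp$ contains a vertex $x\in C(s,F)$ such that $xp$ is clear from $x$.
\end{lemma}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.9]
\draw[thick] (0,0) -- (10,0);
\draw[thick] (6.5,0) -- (7.7,0.8);
\draw[line width=1.8pt,red] (7.7,0.8) -- (8.45,1.3);
\foreach \p/\n in {0/s,2.5/x,6.5/c,10/p}{
  \fill (\p,0) circle (2pt);
  \node[below] at (\p,-0.05) {$\n$};
}
\fill (7.7,0.8) circle (2pt);
\fill (8.45,1.3) circle (2pt);
\node[right] at (8.45,1.3) {$b$};
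\node[above left] at (8.1,1.05) {$e$};
\fill (5,0) circle (2pt);
\draw[->,blue,thick] (2.55,0.12) to[bend left=35] node[above] {$\lambda$} (4.95,0.12);
\draw[<->] (2.5,-0.8) -- node[below] {$2^\ell$} (6.5,-0.8);
\end{tikzpicture}
\caption{If $xp$ meets the block of a fault $e$, then the jump towards $e$ stays on $xp$.}
\label{fig:jump}
\end{figure}

\begin{proof}
Let $x$ be a vertex of $sp$ such that $xp$ is not clear from $x$. We first show that some jump from $x$ moves along $xp$. The segment $xp$ meets the block of some $e\in F\cap T_x$, so it passes through the anchor $c$ of $e$. Let $b$ be the lower endpoint of $e$ and $\ell$ its level in $T_x$ (see Figure~\ref{fig:jump}). Then $|sc|=|sx|+2^\ell$ and $|cb|=d_x(e)-2^\ell<2^\ell$. Therefore
\[
d_s(e)\ \ge\ |sb|\ \ge\ |sc|-|cb|\ >\ |sx|.
\]
So $e$ is ahead of $x$, and the gap $g$ at $x$ is defined. By the triangle inequality,
\[
g\ \le\ d_s(e)-|sx|\ \le\ d_x(e)\ <\ 2^{\ell+1}.
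\]
Hence $\lambda\le2^{\lfloor\log g\rfloor}\le2^\ell=|xc|$. The jump towards $b$ is therefore allowed, and it ends on $xc$, which is a part of $xp$. It increases the distance from $s$ by exactly $\lambda$.

Now start at $x=s$, and make such jumps as long as $xp$ is not clear from $x$. If the gap is a power of two, then after the jump a fault attaining the gap is no longer ahead. Otherwise, the gap after the jump is $2^{\lfloor\log g\rfloor}$, a power of two. So every two jumps reduce the number of faults ahead. A jump needs a fault ahead, so the process stops after at most $2f$ jumps.
\end{proof}

\section{From clear segments to an intermediate vertex}\label{sec:inter}

\begin{lemma}\label{lem:inter}
Let $P=xy\DIA F$ be a concatenation of segments $S_0,\dots,S_k$, where $k\ge1$, $S_0$ is clear from $x$, and $S_k$ is clear from $y$. Then $H(x,y,L_x(F),L_y(F))$ contains a vertex $z$ of $P$ such that $P[x,z]$ and $P[z,y]$ are both $(k-1)$-decomposable.
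\end{lemma}

\begin{proof}
Consider the search tree for $x$, $y$, $I=L_x(F)$ and $J=L_y(F)$. Call a block \emph{needed} if it is a block of $T_x$ with level in $I$ that meets $S_0$, or a block of $T_y$ with level in $J$ that meets $S_k$. There are at most $|I|+|J|\le2f$ needed blocks, and together with $A_0$ they cover all edges of $S_0$ and $S_k$. The set $F$ is disjoint from $A_0$ by the choice of $I$ and $J$. It is disjoint from the needed blocks because the two segments are clear.

Start at the root. While the current label $A$ is such that $\DD(x,y,A)$ meets a needed block $B$, go to the child with label $A\cup B$. A maximiser is disjoint from the label of its node, so it meets no block added earlier. Hence the walk stops within $2f$ steps, at a node with some label $A$. Its maximiser $F^*=\DD(x,y,A)$ meets neither $A_0$ nor a needed block, so \emph{$F^*$ meets neither $S_0$ nor $S_k$}. Moreover, $F$ is disjoint from $A$, so
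\begin{equation}\label{eq:max}
w(xy\DIA F^*)\ \ge\ w(xy\DIA F)\ =\ w(P).
\end{equation}

If $F^*$ contains an edge of $P$, then this edge lies on some $S_i$ with $0<i<k$. Let $z$ be one of its endpoints. Then $z$ is in the list, $P[x,z]$ consists of $i+1\le k$ segments, and $P[z,y]$ consists of $k-i+1\le k$ segments.

Otherwise $P$ avoids $F^*$, so \eqref{eq:max} and uniqueness give $P=xy\DIA F^*$. Then the list contains the last vertex $z$ of the longest prefix of $P$ that is a segment. This prefix includes $S_0$. Thus $P[x,z]$ is one segment, and $P[z,y]$ is a suffix of the concatenation of $S_1,\dots,S_k$.
\end{proof}

\section{The \textsc{Query} algorithm}\label{sec:query}

The oracle answers the query $(s,t,F)$ by calling $\QU(s,t,F,2f)$.

\begin{algorithm}[ht]
\DontPrintSemicolon
\caption{$\QU(s,t,F,k)$}
\lIf{$st$ avoids $F$}{\Return $|st|$}
\lIf{$k=0$}{\Return $\infty$}
$\mathit{ans}\leftarrow\infty$\;
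\ForEach{$x\in C(s,F)$, $y\in C(t,F)$ and $z\in H(x,y,L_x(F),L_y(F))$}{
  $r\leftarrow$ the sum of $\QU(u,v,F,k-1)$ over $(u,v)=(s,x),(x,z),(z,y),(y,t)$\;
  $\mathit{ans}\leftarrow\min\{\mathit{ans},r\}$\;
}
\Return $\mathit{ans}$\;
\end{algorithm}

\begin{lemma}\label{lem:correct}
$\QU(s,t,F,2f)$ returns $|st\DIA F|$.
\end{lemma}

\begin{proof}
By induction on $k$, every finite value of $\QU(s,t,F,k)$ is the length of a walk from $s$ to $t$ in $G\setminus F$. So the output is never too small, and it is $\infty$ if $F$ separates $s$ from $t$. By Lemma~\ref{lem:decomp}, it remains to show that $\QU(s,t,F,k)\le|P|$ whenever $P=st\DIA F$ is $k$-decomposable. We again use induction on $k$.

If $st$ avoids $F$, the first line returns $|P|$. This covers the case $k=0$. Otherwise, write $P$ as a concatenation of segments $S_0,\dots,S_k$ with $k\ge1$. Apply Lemma~\ref{lem:clear} to $S_0$ from $s$ and to the reversal of $S_k$ from $t$. We obtain $x\in C(s,F)$ on $S_0$ and $y\in C(t,F)$ on $S_k$ such that $P[x,y]=xy\DIA F$ consists of $k+1$ segments, the first clear from $x$ and the last clear from $y$. Let $z$ be the vertex that Lemma~\ref{lem:inter} gives for $P[x,y]$.

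The paths $P[s,x]$, $P[x,z]$, $P[z,y]$ and $P[y,t]$ are all $(k-1)$-decomposable, and each is the lightest path between its ends in $G\setminus F$. By induction, the iteration for $(x,y,z)$ has $r\le|P|$.
\end{proof}

\section{Space and time taken by the oracle}

\paragraph{Space.}
A search tree has at most $\sum_{i=0}^{2f}(2f)^i$ nodes, and each node contributes at most $2f+1$ vertices. So every list has $O(1)$ entries. Write each of $I$ and $J$ as a sorted $f$-tuple padded with blanks. The lists then fit in an array with at most $n^2(\log n+2)^{2f}$ cells, which can be addressed in $O(1)$ time. By Lemma~\ref{lem:la}, everything else takes $O(n^2)$ space. The total is $O(n^2\log^{2f}n)$. A maximiser can be found by trying all sets of at most $f$ edges, so for fixed $f$ the oracle is built deterministically in polynomial time.

\paragraph{Query time.}
The parents and depths in $T_x$ give $d_x(e)$ and tell us whether $e\in T_x$. An edge of $T_s$ with lower endpoint $b$ lies on $st$ exactly when $|sb|\le|st|$ and the ancestor of $t$ at depth $|sb|$ is $b$. Hence the first line of the algorithm and the computation of $L_x(F)$ take $O(1)$ time.

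There are at most $f$ jumps from any vertex, and each is one level ancestor query. So $C(s,F)$ has at most $\sum_{i=0}^{2f}f^i$ vertices and is computed in $O(1)$ time. Each call to $\QU$ therefore does $O(1)$ work and makes $O(1)$ recursive calls. The recursion has depth at most $2f$, so a query takes $O(1)$ time; as a function of $f$, the bound is $(2f)^{O(f^2)}$. Together with Lemma~\ref{lem:correct}, this proves Theorem~\ref{thm:main}.

\end{document}
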